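# Balancing Many Covariates in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how well an efficient algorithm can split $n$ units into two groups with nearly equal totals on $m$ covariates. Turner, Meka and Rigollet (2020) achieved imbalance $\exp(-c\log^2 n/m)$ for $m=O(\sqrt{\log n})$ and left higher dimensions open. We achieve $\exp(-A\log^2 n/m)$ in polynomial time for every constant $A$ and every $m\le A\log n$, with no smoothness assumption on the covariate density. This follows from an algorithm that exactly balances any integer covariates of $O(\log^2 n)$ bits satisfying a deterministic non-periodicity condition. Handling more bits would improve on the 1982 bound of Karmarkar and Karp for a single covariate. For Gaussian covariates with $\log^2 n\le m\le n/C$, we give a linear-time algorithm with imbalance $O(\sqrt{m/\log(n/m)})$. This breaks the $\sqrt m$ barrier when $m$ is a power of $n$.

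## 1 Introduction

An experimenter who observes covariates before assigning treatment would like the two arms to look alike. For covariates $\psi_1,\dots,\psi_n\in\mathbb R^m$ and an assignment $D\in\{\pm1\}^n$, a basic measure of the difference between the arms is the imbalance

$$
\Delta(D)=\Big|\sum_{i=1}^n D_i\psi_i\Big|_\infty. \tag{1}
$$

Minimizing (1) is known in computer science as vector balancing, and for $m=1$ as number partitioning.

Suppose, for example, that the covariates are independent standard Gaussians. Coin flips give an imbalance of order at least $\sqrt n$. Turner, Meka and Rigollet (2020) showed that the best assignment has imbalance of order $\sqrt n\,2^{-n/m}$ when $m\to\infty$ and $m=o(n)$. Their proof does not find this assignment.

They also gave a polynomial-time algorithm with imbalance $\exp(-c\log^2 n/m)$, which requires $m=O(\sqrt{\log n})$. This bound would remain polynomially small for $m$ as large as a multiple of $\log n$. They asked what is achievable in higher dimensions, in particular when $m$ is a power of $n$, where even $o(\sqrt m)$ appeared to be a bottleneck. To our knowledge, the best guarantees for $\sqrt{\log n}\ll m\ll n$ have remained of order $\sqrt m$.

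We improve on this throughout the range. Our contributions are as follows.

1. In Section 3, we give a polynomial-time algorithm that balances integer covariates exactly, subject only to parity. It applies to every input of $O(\log^2 n)$ bits per unit that satisfies the spread condition of Section 2.

2. In Section 3.1, we deduce the bound $\exp(-A\log^2 n/m)$ for every fixed $A$ and all $m\le A\log n$. In particular, imbalance $n^{-K}$ is attainable in polynomial time for any constant $K$ and any $m=O(\log n)$. We also show that the bit range of the integer theorem cannot be enlarged without improving the best known bound for number partitioning.

3. In Section 4, we obtain imbalance $O(\sqrt{m/\log(n/m)})$ in linear time for Gaussian covariates with $\log^2 n\le m\le n/C$. For $m=n^\gamma$ with fixed $0<\gamma<1$, this is $O(\sqrt{m/\log n})$.

These are upper bounds. We do not prove that they are optimal among all polynomial-time algorithms.

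### 1.1 Related Literature

For $m=1$, Karmarkar and Karp (1982) achieve imbalance $\exp(-\Omega(\log^2 n))$, and no polynomial-time method is known to improve the order of this exponent. Vafa and Vaikuntanathan (2025) rule out $\exp(-\log^{3+\epsilon}n)$ under a lattice assumption. The closest work to ours is the multivariate differencing algorithm of Turner, Meka and Rigollet (2020), which assumes a Lipschitz density. Krieger, Azriel and Kapelner (2019) study greedy switching for fixed $m$.

Flaxman and Przydatek (2005) solve random modular subset sum problems with $O(\log^2 n)$ bits. Galil and Margalit (1991) and Bringmann and Wellnitz (2021) treat dense deterministic instances, whose entries have polynomial size. Fourier conditions like ours go back to Halász (1977). They underlie the existence results of Kuperberg, Lovett and Peled (2017), Hoberg and Rothvoss (2019), and Franks and Saks (2020), which allow much larger $m$ but give no algorithm.

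In high dimensions, Bansal and Spencer (2020) obtain $O(\sqrt m)$ online for Rademacher inputs, and Wengiel (2026) covers Gaussian inputs. When $m/n$ is fixed, the problem is the symmetric binary perceptron. There, Gamarnik, Kızıldağ, Perkins and Xu (2022) find a barrier for stable algorithms at the scale $\sqrt{m/\log(n/m)}$. For recent algorithms in proportional regimes, see Zhang and Li (2026). A similar logarithmic gain for signing random symmetric matrices appears in Kızıldağ and Li (2026) and Chen and El Alaoui (2026). Our focus is $m=o(n)$.

We use several existing ideas. Lemma A.1 is a variant of Karmarkar–Karp differencing that merges tuples instead of pairs; see also Wagner (2002). Hiding a target at a random position of a homogeneous instance is a device of Micciancio and Regev (2007). Decoding with powers of two follows the lattice trapdoors of Micciancio and Peikert (2012). Repairing large coordinates in shrinking rounds is due to Kim and Roche (1998).

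## 2 Setting and Designs

Logarithms are natural, $[n]=\{1,\dots,n\}$, and $e_1,\dots,e_m$ is the standard basis. For real $t$, let $\|t\|$ be the distance from $t$ to the nearest integer. Running times for real inputs count arithmetic operations.

We first consider integer covariates $a_1,\dots,a_n\in\mathbb Z^m$. Continuous covariates will be reduced to this case by rounding. Every assignment satisfies $\sum_iD_ia_i\equiv\sum_ia_i \pmod 2$, so we call $z\in\mathbb Z^m$ *admissible* if it has this parity in every coordinate.

Periodicity can create further obstructions. For example, if every $a_i$ is divisible by three, then so is every signed sum. The next condition rules out exact and approximate periodicity.

**Definition 2.1 (Spread).** Let $H\ge1$ and $\lambda>0$. The vectors $a_1,\dots,a_n\in\mathbb Z^m$ are *$(H,\lambda)$-spread* if $|a_i|_2\le H$ for all $i$ and

$$
\frac1n\sum_{i=1}^n\|\langle\theta,a_i\rangle\|^2\ge\lambda
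\quad\text{for all }\theta\in[-\tfrac12,\tfrac12]^m\text{ with }|\theta|_2\ge\frac1{2H}. \tag{2}
$$

The condition is deterministic, and the algorithm never needs to check it. It holds with high probability in each of the random models of Section 3.1.

**Switches.** A matched pair has two orientations, which contribute opposite vectors to the signed sum. We use larger groups with the same property. A *switch* for $t\in\mathbb Z^m$ is a vector $c\in\{-1,0,1\}^n$ with $\sum_ic_ia_i=t$. Assigning the units in its support according to $c$ or $-c$ contributes exactly $t$ or $-t$.

Disjoint switches for $e_l,2e_l,\dots,2^Je_l$ can therefore cancel any odd number of absolute value below $2^{J+1}$ in coordinate $l$, without affecting the other coordinates. The main task is to construct such switches.

## 3 Algorithm and Balance Guarantee

Fix $A\ge1$ and $0<\delta\le1/40$. Set

$$
\lambda=n^{-\delta},\qquad N=\lceil n^\delta\rceil,\qquad w=\lceil N^2\lambda^{-3}\log^5n\rceil,
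$$

and let $J$ be the integer with $H/\lambda\le2^J<2H/\lambda$. Given a target $z$ and a starting assignment $D^0$, the algorithm has three steps.

1. *Switch construction.* For each $t=2^je_l$ with $l\in[m]$ and $0\le j\le J$, run $\lceil4N\log n\rceil$ independent trials of the procedure below. Keep the switch from the first successful trial. Report failure if some $t$ has no success, or if any unit is drawn twice during this step.

2. *Greedy adjustment.* Let $F$ be the set of units outside the retained switches. Start from $D_i=D_i^0$ on $F$, and write $y=\sum_{i\in F}D_ia_i-z$. While $|y|_2\ge2H/\lambda$, flip a unit $i\in F$ that maximizes $\langle y,D_ia_i\rangle$.

3. *Binary correction.* Orient the switches so that their total contribution is $-y$.

**Planted Trials.** For $r\in[N]$ and $s\in[w]$, independently draw a uniform index $I_{rs}\in[n]$ and a coefficient $\sigma_{rs}$ equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Draw an independent uniform $p\in[N]$, and form

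$$
S_r=\sum_{s=1}^w\sigma_{rs}a_{I_{rs}},\qquad U_r=S_r-t\,\mathbb 1\{r=p\}.
$$

Pass only $U_1,\dots,U_N$ to the deterministic routine of Lemma A.1. It returns a nonzero $\gamma\in\{-1,0,1\}^N$ with $\sum_r\gamma_rU_r=0$.

The trial succeeds if $\gamma_p\ne0$. In that case $\sum_r\gamma_p\gamma_rS_r=t$. Giving unit $I_{rs}$ the coefficient $\gamma_p\gamma_r\sigma_{rs}$ then defines a switch for $t$, provided the indices are distinct.

The reason this works is that the spread condition makes the law of $S_r$ almost invariant under translation by $t$. The routine cannot tell which block was shifted, so it cannot systematically avoid that block.

**Theorem 3.1 (Exact Balance).** *Fix $A\ge1$ and $0<\delta\le1/40$, and let $n$ be sufficiently large. Suppose $a_1,\dots,a_n$ are $(H,n^{-\delta})$-spread and*

$$
m\log(nH)\le A\log^2n. \tag{3}
$$

*The algorithm runs in time polynomial in $n$, and step 1 succeeds with probability at least $1-n^{-1/2}$. On that event, for every admissible $z$ with $|z|_2\le n^{1-\delta}H$ and every $D^0\in\{\pm1\}^n$, the output satisfies*

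$$
\sum_{i=1}^nD_ia_i=z,\qquad
\#\{i:D_i\ne D_i^0\}\le\frac{n^\delta}{H}\Big|\sum_iD_i^0a_i-z\Big|_2+n^{8\delta}.
$$

The probability refers only to the algorithm's own randomness. For $m=1$, the theorem solves subset sum for every spread instance with $O(\log^2 n)$-bit entries and every target within $n^{1-\delta}H/2$ of half the total.

### 3.1 Extensions

**Continuous Covariates.** Our main application needs only a bound on the densities of one-dimensional projections.

**Theorem 3.2 (Continuous Covariates).** *Fix $A\ge1$ and $0<\delta\le1/40$, and let $n$ be sufficiently large. Let $m\le A\log n$ and $1\le M\le n^{\delta/5}$. Suppose $\psi_1,\dots,\psi_n\in\mathbb R^m$ are independent, $|\psi_i|_2\le M$, and $\langle u,\psi_i\rangle$ has a density bounded by $M$ for every $i$ and every unit vector $u$. Then a randomized polynomial-time algorithm finds, with probability at least $1-2n^{-1/2}$, an assignment with*

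$$
\Delta(D)\le\exp(-A\log^2n/m). \tag{4}
$$

*Given any starting assignment $D^0$, which may depend on the covariates, it changes at most $n^\delta|\sum_iD_i^0\psi_i|_2+2n^{8\delta}$ signs.*

The covariates need not be identically distributed, and their coordinates may be dependent. For standard Gaussians, condition on $\max_i|\psi_i|_2\le\log n$. This event has probability $1-o(1)$, and conditioning on it preserves independence across units and at most doubles each density. Thus (4) holds with probability $1-o(1)$ for Gaussian covariates.

**Binary Covariates.** For indicators, the algorithm attains the exact minimum of (1).

**Corollary 3.3 (Binary Covariates).** *Let $m\le A\log n$, and let the entries of the $a_i$ be independent Bernoulli$(\pi)$ variables with $n^{-1/100}\le\pi\le1/2$. With probability $1-o(1)$, a polynomial-time algorithm finds $D$ with $\sum_iD_ia_i\in\{0,1\}^m$.*

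**The Bit Range.** Vectors uniform on $\{0,\dots,q-1\}^m$ are spread with high probability when $m$ and $\log q$ are polylogarithmic in $n$ (Appendix A.1). The next result shows what an extension of Theorem 3.1 to longer inputs of this kind would imply.

**Proposition 3.4 (Converse).** *Let $q\ge2$, and let the $a_i$ be independent and uniform on $\{0,\dots,q-1\}^m$. Suppose a polynomial-time algorithm, with probability at least $1/2$, solves $\sum_iD_ia_i=z$ for every admissible $z$ with $|z|_\infty\le q$. Then $n$ independent uniform numbers in $[0,1]$ can be balanced to within $(n+1)q^{-m}$ in polynomial time, with probability at least $1/2$.*

An extension to any sequence with $m\log q=\omega(\log^2n)$ would therefore improve the order of the Karmarkar–Karp exponent.

**Remark 3.5 (Randomization).** Theorem 3.2 can be applied after a conventional design. The cube method of Deville and Tillé (2004), for instance, leaves at most $m$ units to be rounded, so $|\sum_iD_i^0\psi_i|_2\le2mM$. The correction then changes $O(n^{1/5})$ signs. With bounded outcomes, the Horvitz–Thompson estimator moves by $O(n^{-4/5})$, which leaves its $\sqrt n$-scale limit law unchanged.

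If $D^0$ and $-D^0$ have the same law given the covariates, exact unbiasedness can also be kept. Draw a fair sign $\varsigma$, correct $\varsigma D^0$, and multiply the result by $\varsigma$. On failure, keep $D^0$.

## 4 Balance in High Dimensions

When $m$ is much larger than $\log n$, we use a different method. We divide some of the units into pools and flip a fixed number of units from each pool. The contribution of the pool means is then known in advance. For Gaussian data, the deviations from those means are independent of the means, so each pool supplies fresh randomness.

Write

$$
L=\log(n/m),\qquad K=m/L,\qquad B=\lfloor(n/m)^{1/4}\rfloor.
$$

Fix an absolute constant $c_0\in(0,1]$ such that the expected maximum of $B$ independent standard normals is at least $c_0\sqrt L$ whenever $n/m\ge256$. Put $C_1=4096/c_0^2$.

Let $k_1$ be the power of two in $[\sqrt{nm},2\sqrt{nm})$, and set $k_s=2^{1-s}k_1$. Let $S$ be the last index with $k_S\ge C_1K/\log n$. Define $\theta_s\ge0$ by $\theta_s^2=2\max\{0,\log(C_1K/k_s)\}$.

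1. *Pooling.* Fix disjoint pools $P_1,\dots,P_S\subseteq[n]$ with $|P_s|=Bk_s$, and let $\bar\psi_s$ be their means. Set $u_0=\sum_i\psi_i-2\sum_sk_s\bar\psi_s$.

2. *Selection.* In round $s$, let $v=u_{s-1}/|u_{s-1}|_2$, or any unit vector if $u_{s-1}=0$. Sort $P_s$ by $\alpha_i=\langle v,\psi_i-\bar\psi_s\rangle$. Among the windows of $k_s$ consecutive units, choose $T_s$ to make $\sum_{i\in T_s}\alpha_i$ closest to $|u_{s-1}|_2/2$.

3. *Clipping.* Put $\nu_s=u_{s-1}-2\sum_{i\in T_s}(\psi_i-\bar\psi_s)$. Let $b_s$ be $\nu_s$ with each coordinate clipped to $[-2\theta_s\sqrt{k_s},2\theta_s\sqrt{k_s}]$, and set $u_s=\nu_s-b_s$.

After round $S$, assign $D_i=-1$ on $\bigcup_sT_s$ and $D_i=1$ elsewhere.

**Theorem 4.1 (High Dimensions).** *There is an absolute constant $C$ with the following property. If the $\psi_i$ are independent $\mathcal N(0,I_m)$ vectors and $\log^2n\le m\le n/C$, the algorithm uses $O(nm)$ operations and, with probability at least $1-1/n$, returns an assignment with*

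$$
\Delta(D)\le C\sqrt{\frac{m}{\log(n/m)}}.
$$

To see where the logarithm comes from, note that $k$ selected units can move the sum a distance of order $k\sqrt L$ in a chosen direction. They also add noise of length about $\sqrt{km}$. The two effects are comparable at $k\asymp K$, where the noise in each coordinate has size $\sqrt K$. The later rounds remove the unusually large coordinates.

For $m<\log^2n$, appending artificial Gaussian coordinates gives $\Delta(D)=O(\sqrt{\log n})$. Together with Theorem 3.2, this shows that for every fixed $\epsilon>0$, imbalance $\epsilon\sqrt m$ is attainable in polynomial time for Gaussian covariates whenever $m=o(n)$.

## 5 Recommendations for Practice

The algorithm of Section 3 establishes polynomial-time solvability. Its exponent grows with $A$ and $1/\delta$, and its guarantee needs very large $n$, so we do not recommend implementing it as written. Remark 3.5 also shows that the additional balance does not improve first-order precision over a well-balanced starting design.

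The algorithm of Section 4 needs only inner products and sorting. In an experiment, it should be run on covariates multiplied by independent fair signs, with the output multiplied by the same signs. This preserves its guarantee and makes every treatment probability one half. We have analyzed it only for Gaussian covariates, and we have not studied inference under the resulting design. Whether polynomial time can beat $\sqrt{m/\log n}$ when $m=n^\gamma$ remains open.

## A Proof of the Balance Guarantee

Throughout this appendix, $\lambda=n^{-\delta}$ and $n$ is large in terms of $A$ and $\delta$. Implied constants may depend on $A$ and $\delta$.

We first record two consequences of (2). For a unit vector $u$, take $\theta=u/(2H)$. Then $|\langle\theta,a_i\rangle|\le1/2$, so

$$
\frac1n\sum_i\langle u,a_i\rangle^2\ge4\lambda H^2. \tag{5}
$$

If $|\theta|_2\le1/(2H)$, then $\|\langle\theta,a_i\rangle\|=|\langle\theta,a_i\rangle|$. Using (5) in this range and (2) outside it gives

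$$
\frac1n\sum_i\|\langle\theta,a_i\rangle\|^2\ge\lambda\min\{1,4H^2|\theta|_2^2\}
\quad\text{for all }\theta\in[-\tfrac12,\tfrac12]^m. \tag{6}
$$

**Proof of Theorem 3.1.**

*Step 1.* Consider one trial for $t=2^je_l$. The entries of the $U_r$ have absolute value at most $wH+2^J\le V$, where $V=\lceil3wH\rceil$. Since $2NV\le nH$, condition (3) gives

$$
m\log(2NV)\le A\delta^{-2}\log^2N.
$$

Hence Lemma A.1 applies with $\beta=A\delta^{-2}$. It defines a deterministic function $\gamma(U)\ne0$ on all arrays with entries bounded by $V$.

Let $f$ be the law of $S_1$. Given $p$, the array $U$ has law $f^{\otimes N}$ with its $p$-th factor translated by $-t$. By Lemma A.2, this law is within total variation distance $1/(2N)$ of $f^{\otimes N}$. Therefore

$$
P(\gamma_p(U)\ne0)\ge\frac1N\sum_{r=1}^N f^{\otimes N}\{\gamma_r\ne0\}-\frac1{2N}\ge\frac1{2N}.
$$

The last inequality holds because $\gamma$ always has a nonzero coordinate. So all the trials for a given $t$ fail with probability at most $n^{-2}$.

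By (3), there are $m(J+1)=O(\log^2n)$ values of $t$. Each trial draws $Nw=O(n^{6\delta}\log^5n)$ indices. The total number of draws is thus $O(n^{7\delta}\log^8n)\le n^{8\delta}$, and some index repeats with probability at most $n^{16\delta-1}\le n^{-3/5}$.

It follows that step 1 succeeds with probability at least $1-n^{-1/2}$. On this event the switches have disjoint supports, whose union $G=[n]\setminus F$ satisfies

$$
|G|=O(n^{6\delta}\log^7n)\le\lambda n.
$$

*Step 2.* Suppose $|y|_2\ge2H/\lambda$, and let $u=y/|y|_2$. By (5) and $|a_i|_2\le H$, we have $\sum_i|\langle u,a_i\rangle|\ge4\lambda nH$. Removing $G$ and using $|z|_2\le\lambda nH$ gives

$$
\sum_{i\in F}|\langle u,D_ia_i\rangle|\ge3\lambda nH,
\qquad
\sum_{i\in F}\langle u,D_ia_i\rangle=|y|_2+\langle u,z\rangle\ge-\lambda nH.
$$

Adding these inequalities shows that the positive terms sum to at least $\lambda nH$. The selected unit therefore has $\langle u,D_ia_i\rangle\ge\lambda H$. After it is flipped,

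$$
|y-2D_ia_i|_2^2\le|y|_2^2-4\lambda H|y|_2+4H^2\le|y|_2^2-2\lambda H|y|_2\le(|y|_2-\lambda H)^2.
$$

So every flip reduces $|y|_2$ by at least $\lambda H$. Initially $|y|_2\le\rho+H|G|$, where $\rho=|\sum_iD_i^0a_i-z|_2$. The loop thus ends after at most $(\rho+H|G|)/(\lambda H)$ flips. Since $\rho\le2nH$, this is polynomial in $n$.

*Step 3.* Modulo two, $\sum_{i\in G}a_i$ equals the sum of the switch values, which is the all-ones vector. Since $z$ is admissible, every coordinate of $y$ is odd. Also $|y|_\infty<2H/\lambda\le2^{J+1}$.

The sums $\sum_{j=0}^J\pm2^j$ are exactly the odd integers of absolute value below $2^{J+1}$, and the signs can be read from a binary expansion. Hence the switches can be oriented to contribute $-y$, which gives $\sum_iD_ia_i=z$.

The number of changed signs is at most

$$
|G|+\frac{\rho+H|G|}{\lambda H}\le\frac{n^\delta\rho}{H}+n^{8\delta}.
$$

Each step uses polynomially many operations on integers with $O(\log^2n)$ bits. ∎

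**Lemma A.1 (Zero Sums).** *Fix $\beta\ge1$. For all sufficiently large $N$, there is a deterministic algorithm with running time $N^{O_\beta(1)}$ for the following problem. Given $U_1,\dots,U_N\in\mathbb Z^m$ with entries bounded by an integer $V\ge1$, where $m\log(2NV)\le\beta\log^2N$, find a nonzero $\gamma\in\{-1,0,1\}^N$ with $\sum_r\gamma_rU_r=0$.*

*Proof.* Put $W=2NV$ and $x_r=\sum_{l=1}^mU_{rl}W^{l-1}$, so that $|x_r|\le W^m\le\exp(\beta\log^2N)$. Each coordinate of $\sum_r\gamma_rU_r$ has absolute value below $W$. Reducing successively modulo $W$ shows that $\sum_r\gamma_rx_r=0$ implies $\sum_r\gamma_rU_r=0$. It therefore suffices to treat the integers $x_r$.

Fix an integer $k>8\beta\log(4k)$. Call a nonzero $\gamma\in\{-1,0,1\}^N$ a *composite*, with value $\sum_r\gamma_rx_r$. Suppose we have $Q\ge\sqrt N$ composites with disjoint supports and values in $[-X,X]$.

While at least $Q/2$ of them are unused, list all $k$-subsets of the unused composites and sort these by total value. There are at least $(\sqrt N/(2k))^k$ subsets, with totals in $[-kX,kX]$. For large $N$, two distinct subsets therefore have totals within $XN^{-k/4}$ of each other.

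Subtract the sum of one subset from the sum of the other. The result is a composite, because common members cancel and the remaining members have disjoint supports. Mark the at most $2k$ members as used. When the loop ends, we have at least $Q/(4k)$ new composites with disjoint supports and values at most $XN^{-k/4}$ in absolute value.

Starting from the $N$ coordinate vectors, we can perform at least $\log N/(2\log(4k))$ such rounds. The final values are then bounded by

$$
\exp\Big(\beta\log^2N-\frac{k\log^2N}{8\log(4k)}\Big)<1.
$$

They are integers, so they vanish. Each round takes time $N^{O(k)}$. ∎

**Lemma A.2 (Translation).** *Under the assumptions of Theorem 3.1, let $f$ be the probability mass function of $S_1$. For every $l\in[m]$ and every integer $|\tau|\le2H/\lambda$,*

$$
\sum_{y\in\mathbb Z^m}|f(y+\tau e_l)-f(y)|\le\frac1N.
$$

*Proof.* We approximate $f$ by a function with only low frequencies in coordinate $l$. By $|\sin\pi t|\ge2\|t\|$ and (6), the Fourier transform of $f$ satisfies

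$$
0\le\hat f(\theta)=\Big(1-\frac1n\sum_i\sin^2\pi\langle\theta,a_i\rangle\Big)^w
\le\exp\big(-4w\lambda\min\{1,4H^2|\theta|_2^2\}\big).
$$

Set $R=\lambda/(HN\log n)$. For $|\theta_l|\ge R$, the choice of $w$ gives

$$
\hat f(\theta)\le\exp(-16w\lambda H^2R^2)\le\exp(-16\log^3n). \tag{7}
$$

Fix an even Schwartz function $\varphi$ on $\mathbb R$ whose transform $\hat\varphi(\omega)=\int\varphi(s)e^{2\pi i\omega s}ds$ takes values in $[0,1]$, equals one on $[-1,1]$, and vanishes outside $[-2,2]$. Define

$$
\kappa(j)=R\varphi(Rj),\qquad h(y)=\sum_{j\in\mathbb Z}\kappa(j)f(y-je_l).
$$

Since $R\le1/4$, Poisson summation gives $\hat h(\theta)=\hat\varphi(\theta_l/R)\hat f(\theta)$ on $[-\frac12,\frac12]^m$. Fourier inversion and (7) then give $\sup_y|f(y)-h(y)|\le\exp(-16\log^3n)$.

Let $\mathcal Q$ be the set of $y\in\mathbb Z^m$ with $|y|_\infty\le wH+n/R$. By (3),

$$
|\mathcal Q|\le(nH)^{3m}\le\exp(3A\log^2n).
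$$

The function $f$ is supported on $|y|_\infty\le wH$. Since $|\varphi(s)|=O(s^{-2})$, this implies

$$
\sum_{y\notin\mathcal Q}|f(y)-h(y)|\le\sum_{|j|>n/R}|\kappa(j)|=O(1/n).
$$

Combining the bounds inside and outside $\mathcal Q$ gives $\sum_y|f(y)-h(y)|=O(1/n)$. Finally,

$$
\sum_y|h(y+\tau e_l)-h(y)|\le|\tau|\sum_j|\kappa(j+1)-\kappa(j)|\le|\tau|R\int|\varphi'|=O\Big(\frac1{N\log n}\Big).
$$

The claim follows from the triangle inequality. ∎

**Lemma A.3 (Random Inputs).** *Let $a_1,\dots,a_n\in\mathbb Z^m$ be independent with $|a_i|_2\le H$, where $H\ge1$ and $m\log(nH)\le\sqrt n$. Suppose $E\|\langle\theta,a_i\rangle\|^2\ge2\lambda$ for all $i$ and all $\theta$ in the range of (2). Then the $a_i$ are $(H,\lambda)$-spread with probability at least $1-e^{-\sqrt n}$.*

*Proof.* The map $\theta\mapsto\|\langle\theta,a_i\rangle\|^2$ is $H$-Lipschitz and takes values in $[0,1/4]$. Cover $[-\frac12,\frac12]^m$ by at most $(nH)^m$ cubes of diameter at most $\lambda/(2H)$. From each cube that meets the range of (2), choose one point of that range.

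At a chosen point, Hoeffding's inequality shows that the average in (2) is below $3\lambda/2$ with probability at most $\exp(-8n\lambda^2)$. A union bound and the Lipschitz property finish the proof. ∎

### A.1 Proofs of the Extensions

**Proof of Theorem 3.2.** Let $\epsilon=\exp(-A\log^2n/m)$, so that $\epsilon\le1/n$. Set $\eta=\epsilon/(2n)$ and $H=2M/\eta$. Define

$$
a_i=\lfloor\psi_i/\eta\rfloor+\zeta_i,
$$

where the floor is coordinatewise and the $\zeta_i$ are independent and uniform on $\{0,1\}^m$. Then $|a_i-\psi_i/\eta|_\infty\le1$, $|a_i|_2\le H$, and $m\log(nH)\le4A\log^2n$.

We verify the hypothesis of Lemma A.3. Put $t=1/(40M^2)$ and fix $\theta$ in the range of (2).

*Case 1.* Suppose $|\theta|_2\le t/(2\sqrt m)$. Let $\xi=\theta/\eta$, so that $|\xi|_2\ge1/(4M)$. The variable $\langle\xi,\psi_i\rangle$ lies in an interval of length $2M|\xi|_2$ and has density at most $M/|\xi|_2$. Hence

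$$
P(\|\langle\xi,\psi_i\rangle\|\le t)\le2t(2M|\xi|_2+2)\frac M{|\xi|_2}\le20M^2t=\frac12.
$$

Moreover, $|\langle\theta,a_i\rangle-\langle\xi,\psi_i\rangle|\le\sqrt m|\theta|_2\le t/2$. Therefore $E\|\langle\theta,a_i\rangle\|^2\ge t^2/8$.

*Case 2.* Otherwise, some coordinate has $|\theta_l|>t/(2m)$. Condition on everything except $\zeta_{il}$. The two equally likely values of $\langle\theta,a_i\rangle$ differ by $\theta_l$, so one of them is at distance at least $|\theta_l|/2$ from $\mathbb Z$. Therefore $E\|\langle\theta,a_i\rangle\|^2\ge t^2/(32m^2)$.

Since $M^4\le n^{4\delta/5}$ and $m\le A\log n$, both bounds exceed $2\lambda$. Apply Lemma A.3, and then Theorem 3.1 with $4A$ in place of $A$ and with the admissible $z\in\{0,1\}^m$. The resulting assignment has

$$
\Delta(D)\le\eta(|z|_\infty+n)\le\epsilon.
$$

Finally,

$$
\frac1H\Big|\sum_iD_i^0a_i-z\Big|_2\le\frac{|\sum_iD_i^0\psi_i|_2+\eta(n+1)\sqrt m}{2M}\le\Big|\sum_iD_i^0\psi_i\Big|_2+1,
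$$

which gives the bound on the number of changed signs. ∎

**Proof of Corollary 3.3.** Take $H=\sqrt m$ and $\delta=1/40$. Every $\theta$ in the range of (2) has a coordinate with $|\theta_l|\ge1/(2m)$. For any real $s$,

$$
(1-\pi)\|s\|^2+\pi\|s+\theta_l\|^2\ge\frac{\pi\theta_l^2}2\ge\frac\pi{8m^2}\ge2\lambda.
$$

Condition on the other coordinates of $a_i$, and apply Lemma A.3. Then apply Theorem 3.1 with $2A$ in place of $A$ and with the admissible $z\in\{0,1\}^m$. ∎

**Proof of Proposition 3.4.** Given uniform numbers $x_i\in[0,1]$, let $a_i$ be the vector of the first $m$ base-$q$ digits of $x_i$. These vectors have the required distribution.

Set $r_0=0$, and successively choose $r_l\in\{0,1\}$ so that $z_l=r_l-qr_{l-1}$ has the parity of $\sum_ia_{il}$. Then $z$ is admissible, $|z|_\infty\le q$, and $\sum_lz_lq^{-l}=r_mq^{-m}$. Truncating the digits changes each $x_i$ by at most $q^{-m}$. So $\sum_iD_ia_i=z$ implies $|\sum_iD_ix_i|\le(n+1)q^{-m}$. ∎

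To see that uniform digit vectors are spread, take $H=q\sqrt m$. Every $\theta$ in the range of (2) has a coordinate with $|\theta_l|\ge1/(2qm)$. For an absolute constant $c>0$,

$$
|Ee^{2\pi i\theta_la_{1l}}|=\Big|\frac{\sin\pi q\theta_l}{q\sin\pi\theta_l}\Big|\le1-c\min\{1,q^2\theta_l^2\}.
$$

Since $2\pi^2\|t\|^2\ge1-\cos2\pi t$ and the coordinates are independent, $E\|\langle\theta,a_1\rangle\|^2\ge c/(8\pi^2m^2)$. Lemma A.3 then applies when $m$ and $\log q$ are polylogarithmic.

## B Proof of the High-Dimensional Guarantee

All constants in this appendix are absolute. We use Gaussian concentration in the following form. If $F$ is a $1$-Lipschitz function of a standard Gaussian vector, then each of the events $F>EF+\sqrt{6\log n}$ and $F<EF-\sqrt{6\log n}$ has probability at most $n^{-3}$.

**Proof of Theorem 4.1.** Take $n/m$ larger than a sufficiently large constant. Since $m\ge\log^2n$ and $L\le\log n$, we have $K\ge\log n$. Thus all $k_s$ are integers, $S=O(\log n)$, and

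$$
k_sL\ge\frac{C_1m}{\log n}\ge C_1\log n\quad(s\le S),\qquad k_S<\frac{2C_1K}{\log n}. \tag{8}
$$

The pools exist because $B\sum_sk_s\le4\sqrt{nm}\,(n/m)^{1/4}\le n$. By telescoping,

$$
\sum_iD_i\psi_i=u_0-2\sum_{s=1}^S\sum_{i\in T_s}(\psi_i-\bar\psi_s)=\sum_{s<S}b_s+\nu_S. \tag{9}
$$

We show by induction that, outside an event of probability $O(Sn^{-3})$,

$$
|u_{s-1}|_2\le c_0k_s\sqrt L\qquad(1\le s\le S). \tag{10}
$$

Each $\psi_i$ enters $u_0$ with coefficient $1$ or $1-2/B$. Concentration therefore gives $|u_0|_2\le2\sqrt{nm}\le c_0k_1\sqrt L$ with probability at least $1-n^{-3}$. This is (10) for $s=1$.

Now assume (10) in round $s$, and write $k=k_s$. Condition on all pool means, all units outside the pools, and all earlier pools. These determine $u_{s-1}$ and $v$. The centered vectors in $P_s$ are independent of this information. In particular, the $\alpha_i$ are distributed as $Bk$ independent standard normals minus their average.

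*The selected direction.* Let $\Gamma$ be the sum of the $k$ largest $\alpha_i$. Splitting the pool into $k$ groups of size $B$ and taking the maximum in each gives $E\Gamma\ge c_0k\sqrt L$. Also, $\Gamma$ is a $\sqrt k$-Lipschitz function of the underlying normals. By concentration and (8), with probability at least $1-n^{-3}$,

$$
\Gamma\ge c_0k\sqrt L-\sqrt{6k\log n}\ge\tfrac12c_0k\sqrt L\ge\tfrac12|u_{s-1}|_2.
$$

The first window has nonpositive sum, and the last has sum $\Gamma$. Consecutive window sums differ by at most the range of the $\alpha_i$, which is at most $6\sqrt{\log n}$ with probability $1-O(n^{-3})$. The chosen window therefore satisfies

$$
\Big||u_{s-1}|_2-2\sum_{i\in T_s}\alpha_i\Big|\le6\sqrt{\log n}.
$$

*The orthogonal directions.* The selection uses the pool only through the $\alpha_i$, which are independent of the components orthogonal to $v$. Given the $\alpha_i$, the orthogonal component of $\sum_{i\in T_s}(\psi_i-\bar\psi_s)$ is therefore Gaussian with covariance $\sigma^2(I-vv')$, where $\sigma^2=k(1-1/B)$.

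On an enlarged probability space, write this component as $\sigma(g-\langle g,v\rangle v)$ with $g\sim\mathcal N(0,I_m)$. With probability $1-O(n^{-3})$, we have $|\langle g,v\rangle|\le\frac52\sqrt{\log n}$ and $|g|_\infty\le3\sqrt{\log n}$. On this event,

$$
\nu_s=\zeta v-2\sigma g\quad\text{for some }|\zeta|\le11\sqrt{k\log n},
\qquad
|\nu_s|_\infty\le17\sqrt{k\log n}. \tag{11}
$$

*The clipped residual.* For $\theta\ge0$, the inequality $(x+\theta)^2\ge x^2+\theta^2$ on $x\ge0$ gives

$$
E(|g_1|-\theta)_+^2\le e^{-\theta^2/2}.
$$

Distance to a cube is $1$-Lipschitz. Hence, with probability at least $1-n^{-3}$,

$$
\operatorname{dist}(g,[-\theta_s,\theta_s]^m)\le\sqrt m\,e^{-\theta_s^2/4}+\tfrac52\sqrt{\log n}.
$$

The norm $|u_s|_2$ is the distance from $\nu_s$ to the clipping cube. Using (11) and $\sigma\le\sqrt k$, we obtain

$$
|u_s|_2\le\sqrt k\,\big(2\sqrt m\,e^{-\theta_s^2/4}+16\sqrt{\log n}\big).
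$$

By the definition of $\theta_s$, we have $me^{-\theta_s^2/2}\le kL/C_1$. By (8), we have $\log n\le kL/C_1$. Since $\sqrt{C_1}=64/c_0$,

$$
|u_s|_2\le\frac{18k\sqrt L}{\sqrt{C_1}}\le\tfrac12c_0k\sqrt L=c_0k_{s+1}\sqrt L.
$$

This completes the induction. The total failure probability is $O(Sn^{-3})\le1/n$.

It remains to bound (9). We have $b_s=0$ whenever $k_s\ge C_1K$. For each $j\ge0$, at most one round has $2^{-j-1}C_1K\le k_s<2^{-j}C_1K$. Therefore

$$
\sum_{s<S}|b_s|_\infty\le2\sqrt{C_1K}\sum_{j\ge0}2^{-j/2}\sqrt{2(j+1)\log2}=O(\sqrt K).
$$

By (8) and (11), also $|\nu_S|_\infty\le17\sqrt{2C_1K}$. Hence $\Delta(D)=O(\sqrt K)$, as claimed.

The pools are disjoint, so all means and inner products cost $O(nm)$ operations in total. Sorting costs $O(n\log n)=O(nm)$. ∎
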